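\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\textbf{Stable Solutions of the Singular Equation $-\Delta u=u^{-\gamma}$ with a Free Boundary Are One-Dimensional in $\R^3$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $1<\gamma<3$, we consider the singular Lane-Emden-Fowler equation
\[
-\Delta u=u^{-\gamma}
\]
in the set $\{u>0\}$, when the boundary of this set is free. This is the Alt-Phillips problem with a negative power.

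We prove that every stable classical solution in $\R^3$ is one-dimensional. No homogeneity, minimality, symmetry or energy bound is assumed. It follows that stable free boundaries in three dimensions obey a universal curvature bound. We also prove that monotone solutions in $\R^4$ are one-dimensional. In every dimension, we reduce the classification of stable solutions to that of stable cones with an isolated singularity.

The main step is a sheeting theorem, valid in all dimensions, which rules out small necks between two nearly parallel free boundaries. It follows from a Caccioppoli inequality for the tilt of the level sets and a De Giorgi iteration.
\end{abstract}

\noindent 2020 {\bf MSC.} 35J75, 35R35, 35B35, 35B53

\section{Introduction}
\subsection{Motivation}
The behavior of a solution to the singular Lane-Emden-Fowler equation
\begin{equation}\label{eq.main}
-\Delta u=u^{-\gamma}\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ on }\partial\Omega
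\end{equation}
depends strongly on the shape of $\partial\Omega$. Put $\alpha=\frac{2}{1+\gamma}$ and $d=\dist(\cdot,\partial\Omega)$. In a smooth domain with $\gamma>1$ one has $u\sim d^\alpha$, and the energy is finite exactly when $\gamma<3$; see Lazer-McKenna \cite{LM} and Gui-Lin \cite{GL}. Guo-Li-Zhang \cite{GLZ1} showed that the rate can change at a corner, and Wu-Zhang \cite{WZ} found the sharp logarithmic corrections at the vertex of a critical $C^{1,1}$ cone. Global solutions were classified in a half-space by Montoro-Muglia-Sciunzi \cite{MMS}, and in Lipschitz epigraphical cones by Guo-Li-Zhang \cite{GLZ2}.

In these works the domain, with its corners, is prescribed. In the finite energy range $1<\gamma<3$, one can instead let it be chosen by the energy
\begin{equation}\label{eq.energy}
\int_{\{u>0\}}\Big(\frac12|\nabla u|^2+\frac{u^{1-\gamma}}{\gamma-1}\Big)dx .
\end{equation}
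This is the Alt-Phillips functional with a negative power, introduced by De Silva-Savin \cite{DS1}. Its critical points solve \eqref{eq.main} in $\Omega=\{u>0\}$, with the free boundary condition
\begin{equation}\label{eq.fbc}
u=c_0d^\alpha+o(d^{2-\alpha}),\qquad c_0=\big(\alpha(1-\alpha)\big)^{-\frac1{1+\gamma}}.
\end{equation}
Among the one-dimensional profiles $V_\lambda$ used in \cite{WZ}, this condition selects $V_0=c_0t^\alpha$. The problem tends to the one-phase Bernoulli problem as $\gamma\to1$, and to the minimal surface problem as $\gamma\to3$ \cite{DS1,DS2}.

From now on $1<\gamma<3$. We write $u=c_0w^\alpha$ and $s=2\alpha-2\in(-1,0)$, so that \eqref{eq.main} becomes
\begin{equation}\label{eq.w}
\Delta w=\frac s2\cdot\frac{1-|\nabla w|^2}{w}\quad\mbox{in }\Omega=\{w>0\}.
\end{equation}

\begin{defn}[Stable classical solutions]
Let $D\subseteq\R^n$ be open. A continuous function $u\geq0$, $u\not\equiv0$, is a classical solution in $D$ if $\Omega=\{u>0\}$ has smooth boundary in $D$ and lies locally on one side of it, $w$ solves \eqref{eq.w}, and $w$ is smooth in $\overline\Omega\cap D$. It is stable if
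\begin{equation}\label{eq.SZ}
\int_\Omega\big(|D^2u|^2-|\nabla|\nabla u||^2\big)\varphi^2\leq\int_\Omega|\nabla u|^2|\nabla\varphi|^2\quad\mbox{for all }\varphi\in C_c^\infty(D).
\end{equation}
We apply the same words to $w$.
\end{defn}
A classical solution has $|\nabla w|=1$ on $\partial\Omega$, and therefore satisfies \eqref{eq.fbc}. Carducci-Tortone \cite{CT} proved that minimizers of \eqref{eq.energy} are classical near regular free boundary points. They also derived the Sternberg-Zumbrun inequality \eqref{eq.SZ} (see \cite{SZ}) from the non-negativity of the second inner variation of \eqref{eq.energy}.

Can stable free boundaries degenerate and form a corner or a neck? After a blow-up, this becomes a Bernstein problem: \emph{is every stable classical solution in $\R^n$ one-dimensional?}

For minimizers, De Silva-Savin proved flatness when $n=2$ \cite{DS1}. They also proved it when $n\leq4$ and $\gamma$ is close to $1$, and when $n\leq7$ and $\gamma$ is close to $3$ \cite{DS2}. Axially symmetric stable solutions were treated for $n\leq6$ in \cite{CT}. For the Alt-Phillips problem with a positive power at most $2/3$, Fern\'andez-Real \cite{FR} classified stable homogeneous solutions in $\R^3$.

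General stable solutions are considerably harder than minimizers or cones, as the history of the Bernoulli problem shows. There, cones in $\R^3$ were classified by Caffarelli-Jerison-Kenig \cite{CJK} in 2004 (see \cite{JS,OAI} for higher dimensions). Stable solutions in $\R^3$ were classified only in 2025, by Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS}. Dimension four was then settled by Fern\'andez-Real and Serra \cite{FRS}, and dimensions five and six by Long-Zhou \cite{LZ}. To our knowledge, the corresponding question for \eqref{eq.energy} in $\R^3$ was open for every $\gamma\in(1,3)$.

\subsection{Main results}
Our first theorem answers it for the whole range of $\gamma$.

\begin{theorem}\label{thm.bernstein}
Let $u$ be a stable classical solution in $\R^n$, $n=3$. Then, after a rigid motion,
\begin{equation}\label{eq.flat}
u=c_0(x_n)_+^\alpha\qquad\mbox{or}\qquad u=c_0(|x_n|-a)_+^\alpha\ \mbox{ for some }a>0.
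\end{equation}
\end{theorem}

This yields a local curvature bound, and a growth rate whose constant depends neither on the solution nor on its domain.

\begin{theorem}\label{thm.curvature}
Let $u$ be a stable classical solution in $B_1\subseteq\R^3$ with $0\in\partial\Omega$. Then $|D^2w|\leq C(\gamma)$ in $\Omega\cap B_{1/4}$. In particular, the principal curvatures of $\partial\Omega\cap B_{1/4}$ are bounded by $C(\gamma)$, and
\[
|u-c_0d^\alpha|\leq C(\gamma)\,d^{1+\alpha}\quad\mbox{in }\Omega\cap B_{1/8}.
\]
\end{theorem}

For monotone solutions, as in De Giorgi's conjecture, we gain one dimension.

\begin{theorem}\label{thm.monotone}
Let $u$ be a classical solution in $\R^4$ with $\partial_4u>0$ in $\Omega$. Then $u=c_0(x\cdot e-a)_+^\alpha$ for some unit vector $e$ and some $a\in\R$.
\end{theorem}

Finally, the passage from cones to general solutions works in every dimension. A blow-down of $w$ is a locally uniform limit of $w(R_jx)/R_j$ with $R_j\to\infty$. A function is one-dimensional if it depends only on $x\cdot e$ for some unit vector $e$.

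\begin{theorem}\label{thm.alldim}
Let $n\geq3$.
\begin{itemize}
\item[(1)] If a stable classical solution in $\R^n$ has a one-dimensional blow-down, then it has the form \eqref{eq.flat}.
\item[(2)] Suppose that, for $4\leq k\leq n$, every $\alpha$-homogeneous stable classical solution $u$ in $\R^k\setminus\{0\}$ is one-dimensional. Then Theorems~\ref{thm.bernstein} and \ref{thm.curvature} hold in $\R^n$, with constants $C(n,\gamma)$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not claim that dimension three is optimal, and we do not decide the hypothesis of (2) for any $n\geq4$. Our proofs use $s<0$ in several places, so they do not cover the Bernoulli problem.
\end{remark}

\subsection{Key ideas}
A stable solution cannot be compared with competitors. This causes two difficulties.
\begin{itemize}
\item The potential $u^{1-\gamma}$ is infinite at the free boundary, so a pointwise bound on $u$ gives no bound on the energy.
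\item A blow-down may be the double plane $|x_n|$. The solution could then consist of two sheets joined by necks of many different sizes, and improvement of flatness does not apply.
\end{itemize}

Section~\ref{sec.apriori} removes the first difficulty. We prove a gradient bound of Modica type \cite{Mo}. Two Hardy inequalities then give the energy bound and a Sobolev inequality, with constants independent of $\Omega$.

Section~\ref{sec.tilt} removes the second, by a sheeting theorem in the spirit of Schoen-Simon \cite{SS}. As in Bellettini's proof of their theorem \cite{Be}, we test stability with a truncated tilt function and run a De Giorgi iteration. For a semilinear equation, this test controls only the failure of the solution to be two-dimensional; compare the tangential stability inequality used by Florit-Simon and Serra \cite{FS} for the Allen-Cahn equation. We recover the missing curvature in two ways. Where $|\nabla w|$ is close to $1$, we use a divergence identity whose boundary term vanishes by the free boundary condition. Elsewhere, a compactness argument shows that the solution is far from two-dimensional.

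Section~\ref{sec.cones} identifies the blow-downs in $\R^3$, which are not known in advance to have a smooth boundary. The use of the Gauss-Bonnet formula and of the convexity of the zero set comes from \cite{CJK}; we apply the formula on all level curves, with a singular weight.

Section~\ref{sec.proofs} contains the proofs of the four theorems. Conventions are fixed in Appendix~\ref{app.A}, and the known results that we use are stated in Appendix~\ref{app.B}.

\section{A priori estimates for stable solutions}\label{sec.apriori}
\subsection{Classical solutions}
In $\Omega$ we set
\begin{gather*}
p=\nabla w,\quad A=D^2w,\quad P=|p|^2,\quad M=\frac{1-P}{2},\quad m=\frac Mw,\quad \rho=w^sP,\\
\nu=\frac p{|p|},\qquad S=|p|\,|\nabla\nu|,\qquad Z=(\tr A)p-Ap .
\end{gather*}
Equation \eqref{eq.w} reads $\tr A=sm$. Thus $|m|\lesssim|A|$, and $m$ is smooth up to $\partial\Omega$. The set $\{p=0\}$ has measure zero, because $\Delta w\neq0$ on it. If $\tau_1,\dots,\tau_{n-1}$ is an orthonormal basis of $\nu^\perp$, then
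\begin{equation}\label{eq.frame}
S^2=\sum_i|A\tau_i|^2,\qquad Z=|p|\sum_i(A_{ii}\nu-A_{i\nu}\tau_i).
\end{equation}
Hence $|Z|\lesssim|p|S$ and $|A|\lesssim S+|m|$. From $\nabla M=-Ap$ and $\Delta w=sm$ we get
\begin{gather}
w\nabla m=-Ap-mp,\qquad w\Delta m+(2+s)\,p\cdot\nabla m+sm^2=-|A|^2,\label{eq.m}\\
\nabla(w^sM)=w^sZ.\label{eq.F}
\end{gather}

The weight $\rho$ is a constant multiple of $|\nabla u|^2$, and $\Delta\nabla u$ is parallel to $\nabla u$. Therefore $\dv(\rho\nabla\nu)=-w^sS^2\nu$ where $p\neq0$. By the first identity in \eqref{eq.m}, $\partial_\nu\nu=O(w)$ near $\partial\Omega$, so $\rho\nabla\nu$ has no flux through $\partial\Omega$. For every vector $e$ and every admissible $\eta$ (see Appendix~\ref{app.A}), we obtain
\begin{equation}\label{eq.nu}
\int\rho\,\nabla(\nu\cdot e)\cdot\nabla\eta=\int w^sS^2(\nu\cdot e)\,\eta .
\end{equation}
The stability inequality \eqref{eq.SZ} becomes
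\begin{equation}\label{eq.stab}
\int w^sS^2\eta^2\leq\int\rho|\nabla\eta|^2 .
\end{equation}

\begin{lemma}[Gradient bound]\label{lem.modica}
A classical solution in $\R^n$ satisfies $\partial\Omega\neq\emptyset$ and $|\nabla w|\leq1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem.growth}, $\partial\Omega\neq\emptyset$, and after a translation $w\lesssim|x|$. Suppose that $\mu=-m$ is positive somewhere. Let $\zeta=(1-|x|^2/R^2)^2$. We work at a maximum point of $\mu\zeta$ in $\overline{\Omega}\cap\overline{B_R}$, where $R\mu\zeta\to\infty$ as $R\to\infty$. Put $h=(R^2\zeta)^{-1/2}$. Since $w\lesssim R$ and $P=1+2w\mu$,
\[
h=o(\mu),\qquad wh^2=o(\mu),\qquad |p|h=o(\mu),\qquad wh=o(|p|).
\]
At an interior maximum, $|\nabla\mu|\leq4\mu h$ and $\Delta\mu\leq C\mu h^2$. At a boundary maximum, $w=0$ and $p\cdot\nabla\mu\leq4\mu h$. In both cases
\[
w\Delta\mu+(2+s)\,p\cdot\nabla\mu\leq o(\mu^2),\qquad |A|\geq\frac{|\mu p+w\nabla\mu|}{|p|}\geq(1-o(1))\mu .
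\]
By \eqref{eq.m}, the first expression equals $|A|^2+s\mu^2\geq(1+s-o(1))\mu^2$. This contradicts $s>-1$.
\end{proof}

Thus $0\leq M\leq\frac12$ and $m\geq0$. We fix $s_1=\frac{s-1}2\in(-1,s)$.

\begin{lemma}[Energy bounds and Sobolev inequality]\label{lem.energy}
Let $w$ be a stable classical solution in $\R^n$. For all $x\in\R^n$ and $R>w(x)$,
\begin{equation}\label{eq.bounds}
\int_{B_R(x)}w^{s_1}\leq CR^{n+s_1},\quad\int_{B_R(x)}w^s\leq CR^{n+s},\quad\int_{B_R(x)}w^s|A|^2\leq CR^{n-2+s}.
\end{equation}
Moreover, there is a uniform $q>2$ such that, if $w(0)\leq1$ and $\eta$ is admissible and supported in $B_4$, then
\begin{equation}\label{eq.sobolev}
\Big(\int\rho|\eta|^q\Big)^{2/q}\lesssim\int\rho|\nabla\eta|^2 .
\end{equation}
\end{lemma}
\begin{proof}
It is enough to consider Lipschitz $\eta$.

\emph{Step 1: The full Hessian.} A direct computation gives
\[
\dv(w^smMp)=w^s\Big(2m\,Z\cdot p-m^2\big((1+s)P-sM\big)\Big).
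\]
Since $P+2M=1$ and $-1<s<0$, we have $(1+s)P-sM\gtrsim1$. Multiplying by $\eta^2$ and integrating by parts,
\[
\int w^sm^2\eta^2\lesssim\int w^sm|\eta|\big(S|\eta|+|p||\nabla\eta|\big).
\]
The Cauchy-Schwarz inequality, \eqref{eq.stab} and $|A|\lesssim S+m$ now give
\begin{equation}\label{eq.hess}
\int w^s|A|^2\eta^2\lesssim\int\rho|\nabla\eta|^2 .
\end{equation}

\emph{Step 2: The energy.} Let $w(0)\leq1$, so that $w\leq5$ in $B_4$, and let $\eta$ be supported in $B_4$. We have $\dv(w^{1+s_1}p)=w^{s_1}(1+s_1-wm)$. Arguing as in Step 1 and using \eqref{eq.hess},
\begin{equation}\label{eq.hardy}
\int w^{s_1}\eta^2\lesssim\int w^{s_1+2}\big(m^2\eta^2+P|\nabla\eta|^2\big)\lesssim\int\rho|\nabla\eta|^2 .
\end{equation}
Take $\eta=\zeta^l$, where $\zeta$ is a cutoff equal to $1$ in $B_3$ and $1-1/l=s/s_1\in(0,1)$. By H\"older's inequality,
\[
\int w^{s_1}\zeta^{2l}\lesssim\int w^s\zeta^{2l-2}\lesssim\Big(\int w^{s_1}\zeta^{2l}\Big)^{s/s_1}.
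\]
The left-hand side is finite because $s_1>-1$, so it is uniformly bounded. Together with \eqref{eq.hess} and scaling, this gives \eqref{eq.bounds}.

\emph{Step 3: The Sobolev inequality.} The function $v=w|p|\eta$, extended by zero, is Lipschitz in $\R^n$. Since $w|A|\lesssim1$ by Lemma~\ref{lem.interior}, we have $|\nabla v|\lesssim|\eta|+|p||\nabla\eta|$. Let $q_0=\frac{2n}{n-1}$. The usual Sobolev inequality in $B_4$ and \eqref{eq.hardy} give $\|v\|_{L^{q_0}}^2\lesssim\int\rho|\nabla\eta|^2$.

Choose $\lambda\in(0,1)$ with $\lambda q_0+(1-\lambda)s_1=s$, and put $q=\lambda q_0+2(1-\lambda)$. Then $\lambda q_0<1$, so
\[
\rho|\eta|^q\leq|v|^{\lambda q_0}(w^{s_1}\eta^2)^{1-\lambda}.
\]
H\"older's inequality and \eqref{eq.hardy} yield \eqref{eq.sobolev}.
\end{proof}

\subsection{Limits}
\begin{defn}[Weak solutions]
A weak solution is a $1$-Lipschitz function $w\geq0$ on $\R^n$ which solves \eqref{eq.w}, satisfies \eqref{eq.bounds} with some constant $C$, and satisfies \eqref{eq.stab} for all $\eta\in C_c^\infty(\R^n)$. We allow $w\equiv0$.
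\end{defn}

\begin{lemma}[Properties of weak solutions]\label{lem.weak}
\leavevmode
\begin{itemize}
\item[(1)] Let $w_j$ be weak solutions with the same constant and $w_j(0)\leq1$. A subsequence converges locally uniformly to a weak solution $w$, smoothly in $\{w>0\}$, and $w_j^s\mathbf 1_{\{w_j>0\}}\to w^s\mathbf 1_{\{w>0\}}$ in $L^1_{loc}$.
\item[(2)] Let $w$ be a weak solution, let $\Omega'$ be a union of components of $\{w>0\}$, and put $T=w^s\big(p\otimes p-\frac{1+P}2I\big)$. In the sense of distributions in $\R^n$,
\begin{equation}\label{eq.div}
\dv(T\mathbf 1_{\Omega'})=0,\qquad\dv(w^{1+s}p\,\mathbf 1_{\Omega'})=w^s\big((1+s)P+sM\big)\mathbf 1_{\Omega'}.
\end{equation}
\item[(3)] If $w$ is a weak solution and $w(0)=0$, then every limit of $w(rx)/r$ as $r\to0$ or $r\to\infty$ is a $1$-homogeneous weak solution.
\item[(4)] A weak solution independent of $x_n$ is a weak solution in $\R^{n-1}$.
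\end{itemize}
\end{lemma}
\begin{proof}
(1) By \eqref{eq.bounds},
\begin{equation}\label{eq.tail}
\int_{B_R\cap\{0<w_j\leq\eps\}}w_j^s\leq C_R\,\eps^{s-s_1}.
\end{equation}
With Lemma~\ref{lem.interior}, this gives the stated convergence. The right-hand side of \eqref{eq.stab} therefore converges. Fatou's lemma handles its left-hand side and \eqref{eq.bounds}.

(2) Both identities hold pointwise in $\Omega'$. Insert the cutoff $\xi(w/\eps)$ of Appendix~\ref{app.A}. Since $Tp=-w^{1+s}mp$, the errors are bounded by $Cw^s(1+m)\mathbf 1_{\{0<w\leq2\eps\}}$, which tends to $0$ in $L^1_{loc}$.

(3) We use the monotonicity formula of Weiss \cite{We,DS1}. Put
\[
W(r)=r^{-n-s}\int_{B_r}w^s\,\frac{1+P}2-\frac{r^{-n-s-1}}{2+s}\int_{\partial B_r}w^{2+s}.
\]
Integrate $\dv(Tx)=\tr T$ and the second identity in \eqref{eq.div} over $B_r$, and subtract. This gives, for a.e.\ $r$,
\[
W'(r)=r^{-n-s}\int_{\partial B_r}w^s\Big(\partial_rw-\frac wr\Big)^2 .
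\]
By \eqref{eq.bounds}, $W$ is bounded on $(0,\infty)$. Hence each limit satisfies $x\cdot\nabla w=w$ where it is positive, and so it is homogeneous.

(4) Use Fubini's theorem in \eqref{eq.bounds}, and the test functions $\eta(x')\zeta(x_n/R)$ with $R\to\infty$ in \eqref{eq.stab}.
\end{proof}

\section{Estimates of the tilt}\label{sec.tilt}
In this section $n\geq3$, $w$ is a stable classical solution in $\R^n$, and $e$ is a unit vector. We write $p'=p-(p\cdot e)e$, and call $\theta=|p'|/|p|$ the tilt. We say that a point of $\Omega$ is bad if it belongs to
\[
\mathcal B=\{M\geq1/8\}=\{P\leq3/4\}.
\]

\begin{theorem}[Sheeting]\label{thm.sheeting}
For every $k>0$ there is $\eps=\eps(n,\gamma,k)>0$ with the following property. If $w(0)\leq1$ and
\[
\int_{B_2}w^s|p'|^2\leq\eps,
\]
then $B_{1/2}$ contains no bad point, and $\theta\leq k$ in $\Omega\cap B_{1/2}$.
\end{theorem}

Where $p'\neq0$, we put $\omega=p'/|p'|$ and $N=|p'|^2|\nabla\omega|^2$. At such a point we choose the frame in \eqref{eq.frame} with $\tau_1$ in the plane spanned by $\nu$ and $e$. Then
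\begin{equation}\label{eq.N}
N=\sum_{i=2}^{n-1}|A\tau_i|^2,\qquad S^2=N+|A\tau_1|^2,\qquad |p|\,\nabla\theta=\pm\sqrt{1-\theta^2}\,A\tau_1 .
\end{equation}
Stability will control $N$, and the task is to control the remaining term $|A\tau_1|^2$.

\subsection{Bad points}
For $x\in\Omega$ let $B^x=B_{w(x)/2}(x)$. In this ball $w\sim w(x)$ and $|A|\lesssim1/w(x)$.

\begin{lemma}[A solution is not planar near a bad point]\label{lem.bad}
There is a uniform $\kappa_0>0$ such that for every $x\in\mathcal B$ and every $k\in[0,\kappa_0]$,
\begin{equation}\label{eq.bad}
\int_{B^x}w^s(\theta-k)_+N\gtrsim w(x)^{n-2+s},\qquad\int_{B^x}\rho\,(\theta-k)_+^2\gtrsim w(x)^{n+s}.
\end{equation}
\end{lemma}
\begin{proof}
We may assume $x=0$, $w(0)=1$ and $e=\vec e_n$. We claim that, for a uniform $\kappa_0$,
\[
\int_EN\geq\kappa_0,\qquad\mbox{where }E=B_{1/2}\cap\{|p'|\geq2\kappa_0\}.
\]
This implies \eqref{eq.bad}. Indeed, $|E|\gtrsim1$ because $N\lesssim1$ in $B_{1/2}$, and on $E$ we have $\theta-k\geq\kappa_0$ and $P\geq4\kappa_0^2$.

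If the claim fails, Lemma~\ref{lem.weak} (1) gives a weak solution with $w(0)=1$, $M(0)\geq1/8$, and $N=0$ in $B_{1/2}\cap\{p'\neq0\}$. Either $p'\equiv0$ in $B_{1/2}$, or $\omega$ is constant in some smaller ball. In both cases there is an $(n-2)$-dimensional subspace $V$ orthogonal to $\nabla w$ on an open subset of $B_{1/2}$.

By Lemma~\ref{lem.interior}, the component of $\{w>0\}$ containing $0$, and $w$ on it, are invariant under $V$. So $w^sm^2\gtrsim1$ in a tube of fixed radius around $V$, and $\int_{B_R}w^s|A|^2\gtrsim R^{n-2}$ for large $R$. Since $s<0$, this contradicts \eqref{eq.bounds}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.sheeting}}
\begin{lemma}[Caccioppoli inequality for the tilt]\label{lem.cacc}
There is a uniform $\kappa_1\in(0,\kappa_0]$ such that the following holds. Let $0<k\leq\kappa_1$, $f=(\theta-k)_+$ and $r,\delta>0$. Let $\zeta\geq0$ vanish outside $B_{r+\delta}$, with $|\nabla\zeta|\leq1/\delta$. If $w\leq\delta$ on $\mathcal B\cap B_{r+\delta}$, then
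\[
\int\rho|\nabla(f\zeta)|^2\lesssim\mathcal E:=\delta^{-2}\int_{B_{r+2\delta}}\rho f^2 .
\]
\end{lemma}
\begin{proof}
Assume $k\leq\min\{\kappa_0,1/16\}$. No constant below depends on $k$. Consider the finite quantities
\[
\mathcal D=\int\rho|\nabla f|^2\zeta^2,\qquad\mathcal S=\int w^sfS^2\zeta^2,\qquad\mathcal N=\int w^sfN\zeta^2 .
\]

\emph{Step 1: The equation and stability.} Apply \eqref{eq.nu} to each component $\theta\omega_i$ of $\nu$ in $e^\perp$, with $\eta=\omega_if\zeta^2$, and add. We get
\begin{equation}\label{eq.theta}
\int\rho\,\nabla f\cdot\nabla(f\zeta^2)+\int w^s\frac N\theta f\zeta^2=\int w^sS^2\theta f\zeta^2 .
\end{equation}
Since $\theta\leq1$, this gives $\mathcal D\leq\mathcal S+2\sqrt{\mathcal D\mathcal E}$, and so
\begin{equation}\label{eq.a}
\mathcal D\leq2\mathcal S+4\mathcal E .
\end{equation}
By \eqref{eq.stab} with $\eta=f\zeta$, the first integral in \eqref{eq.theta} is at least $\int w^sS^2f^2\zeta^2-\mathcal E$. As $\theta f-f^2=kf$, we obtain
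\begin{equation}\label{eq.b}
\mathcal N\leq k\mathcal S+\mathcal E .
\end{equation}
In the remaining steps we prove that $\mathcal S\lesssim\mathcal N+\mathcal E$.

\emph{Step 2: The bad set.} Let $x\in\mathcal B\cap B_{r+\delta}$. Then $B^x\subseteq B_{r+2\delta}$ and $\sup_{B^x}\zeta^2\leq2\inf_{B^x}\zeta^2+2w(x)^2\delta^{-2}$. By Lemma~\ref{lem.bad},
\[
\int_{B^x}w^s|A|^2\zeta^2\lesssim w(x)^{n-2+s}\sup_{B^x}\zeta^2\lesssim\int_{B^x}w^sfN\zeta^2+\delta^{-2}\int_{B^x}\rho f^2 .
\]
Summing over a Besicovitch subcover gives
\begin{equation}\label{eq.c}
\int_{\mathcal B}w^s|A|^2\zeta^2\lesssim\mathcal N+\mathcal E .
\end{equation}

\emph{Step 3: Large tilt.} Put $Q=\sum_{i\neq j}(A_{ii}A_{jj}-A_{ij}^2)$, where $1\leq i,j\leq n-1$. From \eqref{eq.frame},
\[
|Z|^2=P(S^2+Q),\qquad \dv Z=(\tr A)^2-|A|^2=Q+\frac{2Ap\cdot Z}{P}.
\]
Since $\nabla P=2Ap$, the second identity says that $\dv(Z/P)=Q/P$. With \eqref{eq.F}, we find
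\begin{equation}\label{eq.key}
\dv\Big(w^sM\frac ZP\Big)=w^s\Big(S^2+\Big(1+\frac MP\Big)Q\Big).
\end{equation}
Each term of $Q$ has an index at least $2$. The same is true of
\[
Z\cdot A\tau_1=|p|\sum_{i=2}^{n-1}(A_{ii}A_{1\nu}-A_{i\nu}A_{i1}),
\]
where the terms with $i=1$ have cancelled. Hence \eqref{eq.N} gives
\begin{equation}\label{eq.cancel}
|Q|+|Z\cdot\nabla\theta|\lesssim S\sqrt N\qquad\mbox{where }\theta>0 .
\end{equation}

Fix a smooth function $h$ with $h(P)=0$ for $P\leq1/4$ and $h(P)=1/P$ for $P\geq3/4$. Let $\psi=\xi(8\theta)$, so that $\psi=0$ for $\theta\leq1/8$ and $\psi=1$ for $\theta\geq1/4$. The field
\[
X=w^sM\,h(P)\,\psi\,Z
\]
is smooth in $\Omega$ and is $O(w^{1+s})$ at $\partial\Omega$. On its support $f\geq1/16$, so $|X|\lesssim w^sf^{3/2}|p|S$. By \eqref{eq.key} and \eqref{eq.cancel},
\[
\dv X\geq w^s\big(\psi S^2-CfS\sqrt N\big)\quad\mbox{in }\Omega\setminus\mathcal B,
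\]
while $|\dv X|\lesssim w^s|A|^2$ in $\mathcal B$. We multiply by $\zeta^2$, integrate by parts and use \eqref{eq.c}. This gives
\begin{equation}\label{eq.d}
\int_{\{\theta\geq1/4\}}w^sS^2\zeta^2\lesssim\sqrt{\mathcal S}\big(\sqrt{\mathcal N}+\sqrt{\mathcal E}\big)+\mathcal N+\mathcal E .
\end{equation}

\emph{Step 4: Conclusion.} Where $k<\theta<1/4$, \eqref{eq.N} gives $fS^2\leq fN+\frac4{15}P|\nabla f|^2$. By \eqref{eq.a},
\[
\mathcal S\leq\mathcal N+\frac4{15}(2\mathcal S+4\mathcal E)+\int_{\{\theta\geq1/4\}}w^sS^2\zeta^2 .
\]
With \eqref{eq.d} and Young's inequality, we get $\mathcal S\leq C(\mathcal N+\mathcal E)$. If $Ck\leq1/2$, then \eqref{eq.b} gives $\mathcal S\lesssim\mathcal E$, and \eqref{eq.a} gives $\mathcal D\lesssim\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.sheeting}]
We may assume $k\leq\kappa_1$. For $j\geq0$ let
\[
r_j=\tfrac12+2^{-j-1},\quad\delta_j=2^{-j-3},\quad k_j=k(1-2^{-j-1}),\quad I_j=\int_{B_{r_j}}\rho\,(\theta-k_j)_+^2 ,
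\]
so that $r_j=r_{j+1}+2\delta_j$. Put $\beta=1-2/q$ and $b=\max\{16^{1/\beta},2^n\}$. We show by induction that, if $\eps$ is small,
\begin{equation}\label{eq.ind}
I_j\leq\eps b^{-j}\qquad\mbox{and}\qquad w\leq\delta_j\ \mbox{ on }\mathcal B\cap B_{r_j-\delta_j}.
\end{equation}
Since $\rho\theta^2=w^s|p'|^2$, we have $I_0\leq\eps$. If $x\in\mathcal B\cap B_1$, then $B^x\subseteq B_2$, and \eqref{eq.bad} gives $w(x)^{n+s}\lesssim\eps$. So \eqref{eq.ind} holds for $j=0$.

Assume it holds for $j$. If $x\in\mathcal B\cap B_{r_j-\delta_j}$, then $B^x\subseteq B_{r_j}$. Hence $w(x)^{n+s}\lesssim I_j\leq\eps2^{-nj}$, which gives $w(x)\leq\delta_{j+1}$.

Next, apply Lemma~\ref{lem.cacc} with the level $k_{j+1}$, with $r=r_{j+1}$, $\delta=\delta_j$, and with $\zeta=1$ in $B_{r_{j+1}}$. By H\"older's inequality, \eqref{eq.sobolev} and Chebyshev's inequality,
\[
I_{j+1}\lesssim4^jI_j\Big(\int_{B_{r_j}\cap\{\theta>k_{j+1}\}}\rho\Big)^{\beta}\lesssim k^{-2}16^jI_j^{1+\beta}\leq k^{-2}\eps^{1+\beta}b^{-j}.
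\]
For small $\eps$, this closes the induction. The theorem follows by letting $j\to\infty$ in \eqref{eq.ind}.
\end{proof}

\section{Blow-downs in three dimensions}\label{sec.cones}
\begin{lemma}[Homogeneous weak solutions]\label{lem.cones}
A $1$-homogeneous weak solution in $\R^3$ is one-dimensional.
\end{lemma}

Let $w\not\equiv0$ be such a solution and $g=w|_{\Sp}$. In this section, constants may depend on $w$, and derivatives of $g$ are taken on the sphere. On $\{g>0\}$ we have $p=gx+\nabla g$ and $Ax=0$, while $A=\nabla^2g+gI$ on the tangent plane. Thus
\begin{equation}\label{eq.g}
\Delta g+2g=sm\leq0,\qquad 1-|\nabla g|^2=2M+g^2 .
\end{equation}
In particular $\Delta g<0$, so $\nabla g\neq0$ a.e.\ in $\{g>0\}$, and $g$ vanishes somewhere. Indices $1$ and $2$ will refer to $\mathbf n=\nabla g/|\nabla g|$ and to a unit tangent $\tau$ of the level curve. Since $\tau\perp\nu$, we have $A_{12}^2+A_{22}^2\leq S^2$.

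By \eqref{eq.bounds}, $g^s(1+|A|^2)$ is integrable on $\{g>0\}$. We use radial test functions in \eqref{eq.stab}. The infimum of $\int r^{2+s}\eta'^2dr/\int r^s\eta^2dr$ over $C_c^\infty(0,\infty)$ is $(1+s)^2/4$, so
\begin{equation}\label{eq.radial}
\int_{\{g>0\}}g^sS^2\leq\frac{(1+s)^2}4\int_{\{g>0\}}g^sP .
\end{equation}

Suppose that $g|A|=\lambda$ at a point $x$. By Lemma~\ref{lem.interior}, $g|A|\gtrsim\lambda$ in a disc of radius $c\lambda g(x)$ around $x$. Hence $\lambda^4g(x)^s\lesssim\int g^s|A|^2$, that is,
\begin{equation}\label{eq.decay}
M\lesssim g|A|\lesssim g^{|s|/4}.
\end{equation}
By \eqref{eq.g}, there is $t_0>0$ such that $|\nabla g|\geq1/2$ in $\{0<g\leq t_0\}$.

Let $\Sigma$ be a component of $\{g>0\}$. Put $\Sigma_t=\Sigma\cap\{g>t\}$, $\Gamma=\partial\Sigma_{t_0}$ and $K=\Sp\setminus\Sigma$. The flow of $\nabla g/|\nabla g|^2$ gives a diffeomorphism
\[
Y:\Gamma\times(0,t_0]\to\Sigma\setminus\Sigma_{t_0},\qquad g(Y(y,t))=t .
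\]
So for all $t\leq t_0$, the set $\Sigma_t$ is connected, and its complement consists of the same number $\ell\geq1$ of closed discs. We treat two cases.

\subsection{Case \texorpdfstring{$\ell\geq2$}{l>1}}
\begin{lemma}\label{lem.many}
If $\ell\geq2$, then $\displaystyle\int_\Sigma g^sS^2\geq\frac3{10}(1+s)\int_\Sigma g^sP$.
\end{lemma}
\begin{proof}
\emph{Step 1: The Euler characteristic.} Let $t\in(t_0,\max_\Sigma g)$ be a regular value. Since $g$ is strictly superharmonic in $\Sigma$, each component of $\Sp\setminus\Sigma_t$ meets $K$. It therefore contains one of the $\ell$ discs forming $\Sp\setminus\Sigma_{t_0}$. Writing $b_0$ for the number of components, we get
\[
\chi(\Sigma_t)=b_0(\Sigma_t)+1-b_0(\Sp\setminus\Sigma_t)\geq2-\ell .
\]
For $t\leq t_0$ equality holds. For $t>\max_\Sigma g$ we have $\chi(\Sigma_t)=0\geq2-\ell$, because $\ell\geq2$.

Let $\Phi(t)=t^s\xi(t/\eps)$ with $2\eps<t_0$. Then $\int_0^\infty\Phi'=0$, and $\Phi'<0$ on $[t_0,\infty)$. Hence
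\begin{equation}\label{eq.euler}
\int_0^\infty\Phi'(t)\chi(\Sigma_t)\,dt=\int_{t_0}^\infty\Phi'(t)\big(\chi(\Sigma_t)-2+\ell\big)dt\leq0 .
\end{equation}

\emph{Step 2: Gauss-Bonnet.} For regular $t$ we have $\int_{\partial\Sigma_t}g_{22}/|\nabla g|=|\Sigma_t|-2\pi\chi(\Sigma_t)$. The coarea formula and \eqref{eq.euler} give
\[
\int_\Sigma\Phi'(g)\,g_{22}\geq\int_\Sigma\Phi(g).
\]
On $\Sp$ we also have $\dv(\nabla^2g\,\nabla g-\Delta g\,\nabla g)=|\nabla g|^2-2\det\nabla^2g$. Testing with $\Phi(g)$,
\[
\int_\Sigma\Phi'(g)|\nabla g|^2g_{22}=\int_\Sigma\Phi(g)\big(|\nabla g|^2-2\det\nabla^2g\big).
\]
We subtract and use \eqref{eq.g}:
\[
\int_\Sigma\Phi(g)\big(2M+g^2+2\det\nabla^2g\big)\leq\int_\Sigma g\,\Phi'(g)\,(2m+g)(A_{22}-g).
\]
Both integrands are bounded by $Cg^s(1+|A|^2)$, so we may let $\eps\to0$. Substituting
\[
\det\nabla^2g=smA_{22}-A_{12}^2-A_{22}^2-sM+g^2,
\]
we arrive at
\[
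\int_\Sigma g^s\big(2M+(3+s)g^2\big)\leq\int_\Sigma g^s\big(2A_{12}^2+2A_{22}^2+sgA_{22}\big)\leq\int_\Sigma g^s\Big(\frac52S^2+\frac12g^2\Big).
\]

\emph{Step 3: Conclusion.} Integrating the second identity in \eqref{eq.div} over $B_1$, with $\Omega'$ the cone over $\Sigma$, gives $(3+s)\int_\Sigma g^{2+s}=\int_\Sigma g^s((1+s)P+sM)$. Since $\frac12\leq\frac{3+s}4$,
\[
\frac52\int_\Sigma g^sS^2\geq\int_\Sigma g^s\Big(2M+\frac34\big((1+s)P+sM\big)\Big)\geq\frac34(1+s)\int_\Sigma g^sP .\qedhere
\]
\end{proof}

\subsection{Case \texorpdfstring{$\ell=1$}{l=1}}
\begin{lemma}\label{lem.disc}
If $\ell=1$, then $\Sigma=\{x\cdot e>0\}$ for some unit vector $e$, and $g=x\cdot e$ in $\Sigma$.
\end{lemma}
\begin{proof}
The set $K$ is connected, as a decreasing intersection of closed discs.

\emph{Step 1: The boundary curve.} By \eqref{eq.decay}, the derivative of the field $\nabla g/|\nabla g|^2$ at $Y(y,t)$ is at most $C(1+|A|)\leq Ct^{-1+|s|/4}$, which is integrable in $t$. By Gronwall's inequality, $J=|\partial_yY|\sim1$, and the orthogonal vectors $\partial_yY$ and $\partial_tY$ converge uniformly as $t\to0$. So $Y$ extends to a $C^1$ immersion of $\Gamma\times[0,t_0]$, and $Y(\cdot,0)$ parametrizes $\partial\Sigma$. The area element is comparable to $dy\,dt$.

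\emph{Step 2: $K$ is locally convex.} Fix an arc $I=[y_1,y_2]\subseteq\Gamma$ and a vector $e$ with $\mathbf n\cdot e>0$ on $I\times\{0\}$. Take $\tau=\partial_yY/J$, so that $\partial_y\tau=-J(Y+g_{22}\mathbf n/|\nabla g|)$. Then
\[
\Theta(t):=\big[\tau\cdot e\big]_{y_1}^{y_2}+\int_IJ\,Y\cdot e\,dy=-\int_I(A_{22}-t)\,\sigma\,dy,\qquad\mbox{where }\sigma=\frac{J\,\mathbf n\cdot e}{|\nabla g|}.
\]
The function $\Theta$ is continuous at $0$. For small $t$ we have $\sigma>0$ and $|\partial_t\sigma|\lesssim1+|A|$.

Let $F=t^sM=t^{1+s}m\geq0$. By \eqref{eq.F}, $\partial_tF=t^sA_{22}$. Also $\liminf_{t\to0}\int_IF\,dy=0$, because $F/t$ is integrable. Integrating by parts in $t$ and dropping the non-positive term at $t=\eps$,
\[
\int_0^\eps t^s\Theta\,dt\leq\int_0^\eps\!\!\int_IF|\partial_t\sigma|\,dy\,dt+C\eps^{2+s}\leq C\eps\int_\Sigma g^s(1+|A|^2)+C\eps^{2+s}.
\]
We divide by $\eps^{1+s}$ and let $\eps\to0$. Since $s<0$, we obtain $\Theta(0)\leq0$.

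This means that $v=Y(\cdot,0)\cdot e$ satisfies $v''+v\leq0$ in distributions, with respect to arc length, wherever $\mathbf n\cdot e>0$. For $e=\mathbf n(y_0,0)$ we have $v=v'=0$ at $y_0$, so $v\leq0$ on an arc of fixed length around $y_0$. Thus a short boundary arc lies on one side of each of its tangent great circles, and bounds a convex region on the side opposite to $\mathbf n$.

A point of $\partial\Sigma$ has finitely many preimages under $Y$. By the inverse function theorem, in a small disc around this point, $\Sigma$ is the union of the open $\mathbf n$-sides of the corresponding arcs. In that disc, $K$ is therefore an intersection of convex sets.

\emph{Step 3: $\Sigma$ contains an open hemisphere.} We use the classical local-to-global argument of Tietze and Nakajima. As $K$ is connected and locally convex, its local dimension is constant. If this dimension is at most $1$, then $K$ lies in a great circle and we are done. Otherwise no single point disconnects $K$.

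Any two points of $K$ are joined by a shortest path in $K$, and this path is an arc of a great circle. Let $d_K$ denote its length. If $d_K(a,b)>\pi$, then the point $-a$ separates $\{d_K(a,\cdot)<\pi\}$ from $\{d_K(a,\cdot)>\pi\}$. So $d_K\leq\pi$.

Suppose that a largest open cap in $\Sigma$ has radius less than $\pi/2$. Its boundary contains two distinct points of $K$. The short arc between them lies in $K$ and passes through the cap, which is impossible.

\emph{Step 4: Conclusion.} Let $H=\{x\cdot e>0\}\subseteq\Sigma$ with $|e|=1$. As $g$ is Lipschitz and $\Delta g\in L^1(H)$, Green's formula gives
\[
s\int_Hm\,(x\cdot e)=\int_H(\Delta g+2g)(x\cdot e)=\int_{\partial H}g .
\]
The left-hand side is non-positive, so $m=0$ in $H$ and $g=0$ on $\partial H$. Thus $\Sigma=H$, and $g$ is a first Dirichlet eigenfunction of $H$. Since $P=1$, we get $g=x\cdot e$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.cones}]
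We have $\frac3{10}(1+s)>\frac14(1+s)^2$. By \eqref{eq.radial} and Lemma~\ref{lem.many}, some component has $\ell=1$. By Lemma~\ref{lem.disc}, we may assume that $w=-x_3$ in $\{x_3\leq0\}$.

Let $\Omega'=\{w>0\}\cap\{x_3>0\}$ and $p'=(p_1,p_2,0)$. Test $\dv(T\vec e_3\mathbf 1_{\Omega'})=0$ with $(1-x_3)_+\zeta(x_1,x_2)^2$. Since $T_{33}=-w^s(M+|p'|^2)$, the Cauchy-Schwarz inequality gives
\[
\int_{\Omega'\cap\{x_3<1\}}w^s(M+|p'|^2)\zeta^2\leq4\int_{\Omega'\cap\{x_3<1\}}w^s|\nabla\zeta|^2 .
\]
By \eqref{eq.bounds}, the integral of $w^s$ over a unit cube in this slab is bounded independently of the cube. So the right-hand side tends to $0$ along the usual logarithmic cutoffs of the plane. Hence $p'=0$ in $\Omega'\cap\{x_3<1\}$, and by homogeneity in all of $\Omega'$.
\end{proof}

\section{Proof of main results}\label{sec.proofs}
\begin{proof}[Proof of Theorem~\ref{thm.alldim} (1)]
Let $w_j=w(R_j\,\cdot)/R_j$ converge to a function of $x\cdot e$. By Lemma~\ref{lem.weak} (1), $\int_{B_2}w_j^s|p_j'|^2\to0$. Given $k>0$, Theorem~\ref{thm.sheeting} shows that the tilt of $w$ is at most $k$ in $B_{R_j/2}$ for large $j$. Hence $p'\equiv0$, and $w$ depends only on $x\cdot e$.

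It follows that $Z=0$. By \eqref{eq.F}, $w^sM$ is constant in each component of $\Omega$. It vanishes on $\partial\Omega$, so $|\nabla w|=1$ in $\Omega$. Each component is thus a half-space in which $w=d$, and this is \eqref{eq.flat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.bernstein}]
We may assume $0\in\partial\Omega$. By Lemmas~\ref{lem.modica}--\ref{lem.weak}, $w$ has a blow-down which is a homogeneous weak solution. It is one-dimensional by Lemma~\ref{lem.cones}, and Theorem~\ref{thm.alldim} (1) applies.
\end{proof}

We turn to monotone solutions.

\begin{lemma}[Monotone solutions]\label{lem.mono}
Let $w$ be a classical solution in $\R^n$ with $\partial_ew>0$ in $\Omega$. Then $w$ is stable, and each blow-down is either one-dimensional or invariant in the direction $e$.
\end{lemma}
\begin{proof}
Put $v=\nu\cdot e$. Taking $\eta=\varphi^2/(v+\eps)$ in \eqref{eq.nu} gives $\int w^sS^2\frac v{v+\eps}\varphi^2\leq\int\rho|\nabla\varphi|^2$. Stability follows as $\eps\to0$.

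Let $w_\infty$ be a blow-down. It is homogeneous, so it has no critical points in $\{w_\infty>0\}$. Write \eqref{eq.nu} for the rescalings of $w$, with a radial $\eta\geq0$. The left-hand side passes to the limit, by \eqref{eq.bounds}, \eqref{eq.tail} and the Cauchy-Schwarz inequality. The limit is zero, because the normal of $w_\infty$ is constant along rays. By Fatou's lemma, $w_\infty$ satisfies $S^2\,\partial_ew_\infty=0$.

Suppose that $\partial_ew_\infty\not\equiv0$ in some component of $\{w_\infty>0\}$. By analyticity, $S\equiv0$ there, so $\nu$ is a constant vector $e'$ with $e'\cdot e>0$. By Lemma~\ref{lem.interior} and homogeneity, the component is $\{x\cdot e'>0\}$. This half-space meets every other half-space of this kind, and every non-empty set invariant in the direction $e$. So it is the only component, and $w_\infty$ is one-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.monotone}]
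By Lemma~\ref{lem.mono}, $w$ is stable, and a blow-down is one-dimensional or independent of $x_4$. In the second case it is again one-dimensional, by Lemma~\ref{lem.weak} (4) and Lemma~\ref{lem.cones}. Theorem~\ref{thm.alldim} (1) applies, and the second function in \eqref{eq.flat} is not monotone.
\end{proof}

The remaining proofs use limits in which two sheets of the free boundary might touch back to back; see Lemma~\ref{lem.schauder}. The next lemma disposes of this possibility.

\begin{lemma}[Touching sheets]\label{lem.touch}
Let $w\geq0$ be $1$-Lipschitz in $\R^n$ and solve \eqref{eq.w}. Suppose that two smooth sheets of $\partial\{w>0\}$ touch back to back at $x_0$, and that $w$ is smooth up to each of them. Then $w=|(x-x_0)\cdot e|$ for some unit vector $e$.
\end{lemma}
\begin{proof}
On each sheet $Ap=-mp$ by \eqref{eq.m}. Its mean curvature is therefore $\sum_{i<n}A_{ii}=(1+s)m\geq0$. At a point of back to back contact, the sum of the two mean curvatures is non-positive. So $m(x_0)=0$ from both sides.

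Fix one side, and let $\mathcal L=w\Delta+(2+s)p\cdot\nabla+sm$. Its zeroth order coefficient is non-positive, and $\mathcal Lm=-|A|^2\leq0$. At $x_0$, this gives $\partial_\nu m\leq0$. By the strong maximum principle, either $m\equiv0$ or $m>0$ in the component of $\{w>0\}$ on this side.

Suppose that $m>0$. Take a ball $B_r(z)$ on this side whose closure meets $\{w=0\}$ only at $x_0$, and let $v=|x-z|^{-n}-r^{-n}$. In $B_r(z)\cap B_\delta(x_0)$, for small $\delta$, we have $\Delta v>0$, $p\cdot\nabla v\geq c>0$ and $v=O(\delta)$. So $\mathcal Lv>0$ there, and the maximum principle gives $m\geq\eps v$ for some $\eps>0$. Then $\partial_\nu m(x_0)>0$, a contradiction.

Hence $m\equiv0$ and $A\equiv0$ in the components on both sides. They are complementary half-spaces, and the lemma follows.
\end{proof}

\begin{lemma}[Blow-up at points of large curvature]\label{lem.blowup}
Let $w_j$ be stable classical solutions in $B_1\subseteq\R^n$, with $0\in\partial\{w_j>0\}$ and $\sup_{B_{1/4}}|D^2w_j|\to\infty$. Then suitable rescalings of a subsequence converge to a stable classical solution in $\R^n$ with $A\not\equiv0$.
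\end{lemma}
\begin{proof}
By Lemma~\ref{lem.growth} and interior estimates for \eqref{eq.main}, we have $|\nabla w_j|\lesssim1$ and $|D^2w_j|\lesssim1/d$ in $B_{1/3}$. Let $x_j$ maximize $(\frac13-|x|)|D^2w_j(x)|$ over $\overline{\{w_j>0\}}\cap B_{1/3}$, and put
\[
\lambda_j=|D^2w_j(x_j)|,\qquad\widetilde w_j(y)=\lambda_jw_j(x_j+y/\lambda_j).
\]
In balls exhausting $\R^n$, the functions $\widetilde w_j$ are uniformly Lipschitz and $|D^2\widetilde w_j|\leq2$. Moreover $|D^2\widetilde w_j(0)|=1$, and $0$ is at bounded distance from their free boundaries.

By Lemma~\ref{lem.schauder}, a subsequence converges smoothly, sheet by sheet, to a Lipschitz solution $w$ of \eqref{eq.w} which satisfies \eqref{eq.SZ} and $A\not\equiv0$. The maximum principle argument of Lemma~\ref{lem.modica} uses only linear growth and smoothness up to each sheet, so $|\nabla w|\leq1$. By Lemma~\ref{lem.touch}, no two sheets touch. Thus $w$ is classical.
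\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.curvature}]
If the bound on $D^2w$ failed, Lemma~\ref{lem.blowup} would contradict Theorem~\ref{thm.bernstein}. Since $|\nabla w|=1$ on $\partial\Omega$, the curvature bound follows. Taylor's formula along the segment to a nearest boundary point gives $|w-d|\lesssim d^2$ in $\Omega\cap B_{1/8}$. As $w\sim d$ there, the last estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.alldim} (2)]
We use Federer's dimension reduction. Let $\mathcal W$ be the set of locally uniform limits of stable classical solutions in $\R^n$. It consists of weak solutions, and it is closed under translations, rescalings and limits. By part (1) and Lemma~\ref{lem.blowup}, it suffices to show that its homogeneous members are one-dimensional.

If not, choose a homogeneous $w\in\mathcal W$ which is not one-dimensional, and whose subspace $V$ of translation invariance has the largest dimension. Then $k=n-\dim V\geq4$, by Lemma~\ref{lem.weak} (4) and Lemma~\ref{lem.cones}. Let $w_j\to w$ be stable classical solutions, and let $x\in\partial\{w>0\}\setminus V$.

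A blow-up of $w$ at $x$ is homogeneous and invariant under $V+\R x$. By the choice of $V$, it depends on a single direction $e$. So Theorem~\ref{thm.sheeting} applies to $w_j$, for large $j$, at a fixed small scale around $x$. In a fixed ball around $x$ we obtain $P\geq3/4$ and $\theta\leq1/2$. Hence $|\partial_ew_j|\geq3/4$ in that ball, wherever $w_j>0$.

We claim that $D^2w_j$ stays bounded near $x$. Otherwise, apply Lemma~\ref{lem.blowup} around free boundary points of $w_j$ tending to $x$; these exist by Lemma~\ref{lem.growth} (1). We get a classical solution in $\R^n$ with $|p\cdot e|\geq3/4$ and $A\not\equiv0$. Its restriction to any component is a monotone classical solution. The blow-downs of this restriction also satisfy $|p\cdot e|\geq3/4$ where they are positive, so they are one-dimensional by Lemma~\ref{lem.mono}. Part (1) gives $A\equiv0$, a contradiction.

By Lemmas~\ref{lem.schauder} and \ref{lem.touch}, $w$ is classical near $x$. It therefore defines a homogeneous stable classical solution in $\R^k\setminus\{0\}$ which is not one-dimensional. This contradicts the hypothesis.
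\end{proof}

\appendix
\section{Notations and conventions}\label{app.A}
A constant is uniform if it depends only on $n$ and $\gamma$. Outside Section~\ref{sec.cones}, the symbols $\lesssim$, $\gtrsim$ and $\sim$ hide uniform constants. Integrals and suprema of expressions in $w$ are taken over $\{w>0\}$. The rescalings $w(x_0+rx)/r$ preserve \eqref{eq.w}, \eqref{eq.stab} and \eqref{eq.bounds}. We fix a smooth non-decreasing function $\xi$ with $\xi=0$ on $[0,1]$ and $\xi=1$ on $[2,\infty)$.

For classical solutions, we integrate by parts on $\{w>\eps\}$ and let $\eps\to0$. Each vector field that we use has normal component $O(w^\beta)$ for some $\beta>0$, locally uniformly, so no boundary term remains.

\begin{defn}[Admissible functions]
A function $\eta$ is admissible if it is bounded, has bounded support, is locally Lipschitz on $\overline\Omega\setminus\{p=0\}$, and $|p||\nabla\eta|$ is bounded.
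\end{defn}
By extension and mollification, \eqref{eq.stab} holds for compactly supported Lipschitz functions on $\overline\Omega$. If $\eta$ is admissible, then $\eta_\eps=\eta\,\xi(|p|/\eps)$ is such a function, and
\[
|\eta_\eps-\eta|+|p||\nabla(\eta_\eps-\eta)|\leq C(w,\eta)\,\mathbf 1_{\{|p|\leq2\eps\}}.
\]
Since $\{p=0\}$ has measure zero, \eqref{eq.nu}, \eqref{eq.stab} and \eqref{eq.sobolev} extend to admissible functions.

\section{Review of useful facts}\label{app.B}
\begin{lemma}[Growth]\label{lem.growth}
Let $w$ be a classical solution in $B_1$.
\begin{itemize}
\item[(1)] If $B_r(x)\subseteq\Omega$, then $w(x)\gtrsim r$.
\item[(2)] If $0\in\partial\Omega$, then $w\lesssim d$ in $B_{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
For (1), see \cite[Appendix B]{WZ}. Part (2) is \cite[Lemma 4.3]{DS1}. It is stated there for viscosity solutions, and a classical solution is a viscosity solution by \eqref{eq.fbc}.
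\end{proof}

\begin{lemma}[Interior regularity]\label{lem.interior}
Let $w\geq0$ be $1$-Lipschitz in $\R^n$ and solve \eqref{eq.w}. Then $w$ is analytic in $\{w>0\}$, and $|D^kw|\leq C_kw^{1-k}$ there. If $\partial_ew=0$ in an open subset of a component of $\{w>0\}$, then this component, and $w$ on it, are invariant in the direction $e$.
\end{lemma}
\begin{proof}
The first assertions follow from standard elliptic theory in $B_{w(x)/2}(x)$, where $w\sim w(x)$. For the last one, $\partial_ew$ vanishes in the whole component by analyticity. So $w$ stays constant along a line in the direction $e$, and the line cannot reach $\{w=0\}$.
\end{proof}

\begin{lemma}[Compactness under a Hessian bound]\label{lem.schauder}
Let $w_j$ be classical solutions in a ball, with $w_j$, $\nabla w_j$ and $D^2w_j$ uniformly bounded in $\{w_j>0\}$. Then a subsequence converges locally uniformly to a solution $w$ of \eqref{eq.w}. Near each point, $\partial\{w>0\}$ consists of at most two smooth sheets, and the convergence is smooth up to each sheet. Two sheets can meet only back to back, that is, with opposite inner normals and disjoint positive sides.
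\end{lemma}
\begin{proof}
Let $x_0$ be a free boundary point of $w_j$, with inner normal $\vec e_n$. Since $|\nabla w_j|=1$ on the free boundary, the sheet through $x_0$ is a $C^{1,1}$ graph over a disc of fixed radius. Above this graph, $\partial_nw_j\geq1/2$ up to a fixed height. No other sheet enters this one-sided neighborhood, so a second sheet close to $x_0$ must have almost the opposite normal.

In this neighborhood, the hodograph transform $h$, defined by $h(x',w_j(x))=x_n$, is bounded in $C^{1,1}$, and $\nabla h$ is close to $\vec e_n$. By \cite[Lemma 2.4]{CT}, it solves
\[
\dv\big(y_n^s\,D\mathcal F(\nabla h)\big)=0\ \mbox{ in }\{y_n>0\},\qquad\mathcal F(z)=\frac{1+|z|^2}{z_n},
\]
with zero conormal flux on $\{y_n=0\}$. The function $\mathcal F$ is smooth and uniformly convex near $\vec e_n$. For such equations, \cite[Theorem 1.2]{CT} bounds every $C^{k,\beta}$ norm of $h$ in a smaller half-ball in terms of its $C^{1,\beta}$ norm. The lemma follows from these bounds, Lemma~\ref{lem.growth} (1), interior estimates and the Arzel\`a-Ascoli theorem.
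\end{proof}

\end{document}
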